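\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}
\def\X{\mathfrak{X}}
\def\Y{\mathfrak{Y}}
\def\ZZ{\mathfrak{Z}}
\def\T{\mathcal{T}}
\def\V{\mathcal{V}}
\def\W{\mathcal{W}}
\def\NN{\mathcal{N}}
\def\E{\mathcal{E}}
\def\bA{\mathbf{A}}
\def\bC{\mathbf{C}}
\def\bK{\mathbf{K}}
\def\bL{\overline{L}}
\def\hh{\hat{h}}
\DeclareMathOperator{\Der}{Der}

\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{A uniform gap for geometric canonical height functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the canonical heights of rational points, taken over all endomorphisms of $\P^k$ of degree $d$ and all complex function fields of bounded gonality, form a well-ordered set. In particular, the gap around zero found by Y. Zhang can be chosen independently of the endomorphism. We also show that the points whose height is small compared with the moduli height lie on a hypersurface of bounded degree. As a corollary, the dynamical Lang conjecture holds over complex function fields in every dimension. The uniform gap fails in positive characteristic.
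\end{abstract}

\maketitle

\section{Introduction}
Let $B$ be a smooth complex projective curve and $K=\C(B)$. By the genus and the gonality of $K$ we mean those of $B$. The Weil height $h(x)$ of $x\in\P^N(K)$ is the degree of the corresponding map $B\to\P^N$. An endomorphism $f$ of $\P^k_K$ of degree $d\geq2$ has a canonical height $\hh_f=\lim_j d^{-j}h\circ f^j$, see \cite{CS}. This article concerns the values of $\hh_f$ on $\P^k(K)$ when $f$ and $K$ vary.

Fix a projective embedding over $\Q$ of the moduli space of endomorphisms of $\P^k$ of degree $d$. The {\em moduli height} $h(f)$ is the Weil height of the conjugacy class of $f$. It is an integer, and it vanishes exactly when $f$ is isotrivial.

Y. Zhang \cite{Zh} proved that $\hh_f$ takes no value in $(0,\varepsilon)$ on $\P^k(K)$, for some $\varepsilon>0$ depending on $f$ and $K$. He also showed that $f$ is birationally isotrivial if the $K$-points of height zero are Zariski dense. Our main theorem strengthens both assertions.

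\begin{thm}\label{main}
Fix integers $k\geq1$, $d\geq2$ and $\gamma\geq1$. Let $K$ range over the function fields of complex curves of gonality at most $\gamma$, and $f$ over the endomorphisms of $\P^k_K$ of degree $d$.
\begin{enumerate}
\item The set of all the numbers $\hh_f(x)$, for all such $K$, $f$ and all $x\in\P^k(K)$, is a well-ordered subset of $\R$. In particular, there is $\varepsilon=\varepsilon(k,d,\gamma)>0$ such that $\hh_f(x)<\varepsilon$ forces $\hh_f(x)=0$.
\item There are $c>0$ and $\delta\geq 1$, depending only on $k,d,\gamma$, such that the set
$$\{x\in\P^k(K)\ |\ \hh_f(x)<c\,h(f)\}$$
lies on a hypersurface of degree at most $\delta$.
\end{enumerate}
\end{thm}

So there is a gap to the right of every real number, and its size does not depend on $f$. Point (1) also covers points of bounded degree over $K$, since their fields of definition have bounded gonality.

\begin{rem}\normalfont
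In \cite{Zh} the base is a polarized variety $(B,M)$ of any dimension $b$. This case reduces to ours. If $aM$ is very ample, the intersection of $b-1$ generic members of $|aM|$ is a curve of gonality at most $a^bM^b$ over a field isomorphic to $\C$. Its function field contains $K$, and passing to it multiplies heights by $a^{b-1}$. Hence Theorem \ref{main} holds over $\C(B)$, with constants depending only on $k$, $d$ and $(B,M)$.
\end{rem}

If we allow a term linear in the genus, the constants in (2) no longer depend on the field.

\begin{thm}\label{genus}
There are $C$ and $\delta$, depending only on $k$ and $d$, with the following property. If $K$ has genus $g$ and $f$ is an endomorphism of $\P^k_K$ of degree $d$, then
$$h(f)\leq C\big(\hh_f(x)+g+1\big)$$
for all $x\in\P^k(K)$ outside a hypersurface of degree at most $\delta$.
\end{thm}

We deduce the function field case of the dynamical Lang conjecture (Conjecture 4.98 of \cite{Si} for $k=1$) in every dimension.

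\begin{cor}\label{lang}
There is $c=c(k,d,\gamma)>0$ such that, for $K$ and $f$ as in Theorem \ref{main}, every $x\in\P^k(K)$ with Zariski dense orbit satisfies $\hh_f(x)\geq c\,h(f)$.
\end{cor}

Section \ref{examples} gives two limits to Theorem \ref{main}. The set in (1) need not be discrete, even for a single map. In characteristic $p$, there is no gap independent of $f$. Our constants are not effective, and we do not decide whether $\varepsilon$ can be taken independent of $\gamma$. That would imply the dynamical Lehmer conjecture over complex function fields.

Let us place these results among earlier ones. For a fixed map, the gap is due to R. Benedetto \cite{Be} and M. Baker \cite{Ba} when $k=1$, and to Y. Zhang \cite{Zh} in general. Points of height zero were studied by L. DeMarco \cite{DeM}, by Z. Chatzidakis and E. Hrushovski \cite{CH}, and by T. Gauthier and G. Vigny \cite{GV}, whose theorem we use.

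Lower bounds that are uniform in the map were known in special cases. M. Hindry and J. Silverman \cite{HS} treated elliptic curves. N. Looper and J. W. Yap \cite{LY} recently proved the Lang--Silverman conjecture for abelian varieties over complex function fields, with constants depending on the dimension and the gonality. Z. Gao and K. Gu \cite{GG} then obtained explicit bounds. N. Looper \cite{Lo} proved the dynamical Lang conjecture for polynomials in one variable under the $abcd$ conjecture, and unconditionally over function fields for unicritical polynomials of degree at least five. In a related direction, Z. Ji and J. Xie \cite{JX}, extending work of J. Doyle and B. Poonen \cite{DP}, proved that generic curves of small Moriwaki height in a fixed bifurcating one-parameter family have growing gonality.

Our proof takes place in an ultraproduct of function fields with rescaled heights, in the spirit of the globally valued fields of I. Ben Yaacov and E. Hrushovski \cite{BH}. Ultrafilters, and Weil restriction as a way to handle gonality, also appear in \cite{LY}. We show that the tangent vectors of the sections of small height generate an invariant foliation of non-negative degree, and that its normal bundle has non-negative degree too. This division of the problem is borrowed from M. McQuillan \cite{Mc}, and the use of Siu's inequality for small points comes from X. Yuan \cite{Yu}. It follows that the relative canonical class has non-positive degree. Positivity of direct images then gives coordinates in which $f$ has small height.

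\section{Canonical height function}\label{heights}
We write line bundles additively. A {\em polarized endomorphism} over a field of characteristic zero is a triple $(X,f,L)$, where $X$ is a normal, geometrically integral projective variety of dimension $k\geq1$, $L$ is ample, and $f^*L\cong dL$ with $d\geq2$. It is {\em defined over} a subfield if it is isomorphic to the base change of a triple over that subfield. It is {\em embedded} if $|L|$ realizes $X$ as a projectively normal subvariety of $\P^N$. This can be achieved by replacing $L$ with a multiple.

Let $(X,f,L)$ be embedded over $K=\C(B)$. Then $f$ is given by forms $P_0,\dots,P_N$ of degree $d$, and there are identities $z_i^e=\sum_l Q_{il}P_l$ on $X$. Let $\Delta$ be the least effective divisor on $B$ bounding the poles of all the coefficients of the $P_l$ and $Q_{il}$. For a point $z\neq 0$ of the cone over $X$, and a valuation $v$ trivial on $\C$, we have
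\begin{equation}\label{local}
|\min_l v(P_l(z))-d\min_l v(z_l)|\leq v(\Delta).
\end{equation}
Summing a geometric series gives
\begin{equation}\label{tate}
|\hh_f(x)-d^{-j}h(f^j(x))|\leq d^{-j}\deg\Delta\qquad(j\geq0).
\end{equation}
Whenever we pass to a finite extension of $K$, we divide heights and intersection numbers by its degree.

A {\em model} of $X$ is a projective variety $\pi:\X\to B$ with function field $K(X)$. We pass freely to higher models and identify divisors with their pull-backs. Let $\Pi$ be the class of a fiber, and let $L_j$ be $d^{-j}$ times the pull-back of $\O(1)$ by $f^j:\X\to\P^N$. It is semiample. By \eqref{local}, for $i\geq j$ the difference $L_i-L_j$ is $\Q$-linearly equivalent to a divisor lying between $\pm d^{-j}\pi^*\Delta$. Thus, for nef $D_1,\dots,D_k$,
\begin{equation}\label{error}
|(L_i-L_j)\cdot D_1\cdots D_k|\leq d^{-j}\deg\Delta\ (\Pi\cdot D_1\cdots D_k).
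\end{equation}
The same estimate holds on models of any variety mapping to $X$. So intersection numbers involving $L_j$ converge as $j\to\infty$, and we denote their limits by writing $\bL$ in place of $L_j$. Since $f$ has topological degree $d^k$, the projection formula gives
\begin{equation}\label{zero}
\bL^{k+1}=0,\qquad f^*D\cdot\bL^k=D\cdot\bL^k.
\end{equation}

Recall that the Chow form of a subvariety of $\P^l_K$ of dimension $e$ has height $\O(1)^{e+1}\cdot\Y$, where $\Y$ is its closure in $\P^l\times B$. In characteristic zero, the Chow coordinates generate the field of definition of the subvariety.

We will use the following consequence of Theorem A of \cite{GV} and its corollary.

\begin{thm}[Gauthier--Vigny]\label{GVthm}
Let $(X,f,L)$ be a polarized endomorphism over the function field $K_1$ of a normal complex projective variety. If the points of $X(K_1)$ of canonical height zero are Zariski dense, then $(X,f,L)_{\overline{K_1}}$ is defined over $\C$.
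\end{thm}

\begin{lem}\label{quotient}
Let $k_0\subset k_1$ be algebraically closed fields with $k_0\cong\C$, and let $(X,f,L)$ be a polarized endomorphism over $k_1$. Suppose that there are dominant rational maps $\varphi:Y\dashrightarrow Y$ over $k_0$ and $p:Y_{k_1}\dashrightarrow X$ such that $p\circ\varphi=f^b\circ p$ for some $b\geq1$. Then $(X,f,L)$ is defined over $k_0$.
\end{lem}

\begin{proof}
All the data are defined over a finitely generated extension $K_1$ of $k_0$, and we may assume $K_1\neq k_0$. Fix forms representing $p$. The orbit of a very general $y\in Y(k_0)$ is well defined and avoids their common zeros. The points $f^{bi}(p(y))=p(\varphi^i(y))$ are values of these forms at constant points, so their heights relative to $K_1/k_0$ are bounded. Thus the points $p(y)$ have canonical height zero. They are Zariski dense, and Theorem \ref{GVthm} applies.
\end{proof}

\section{Preliminaries on invariant foliations}
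In this section we bound the degree of the conormal bundle of an invariant foliation. The integration by parts in the proof is the one used by J.-P. Demailly in \cite{Dem}.

\begin{prop}\label{conormal}
Let $(X,f,L)$ be an embedded polarized endomorphism over $K$. Let $\W\subset\Der_\C K(X)$ be a $K(X)$-subspace which is closed under brackets and not contained in $\Der_KK(X)$. Assume that its annihilator $\NN\subset\Omega_{K(X)/\C}$ has dimension $q\geq1$ and satisfies $f^*\NN\subset\NN$. If $G$ is a line bundle on a smooth model $\X$ and $\eta:G\to\Omega^q_\X$ is a non-zero morphism with values in $\det\NN$, then $G\cdot\bL^k\leq0$.
\end{prop}

\begin{proof}
Put $r=k-q$, so that $\W$ has rank $r+1$.

\smallskip
{\em Step 1: $\W$ is uniformly transverse to the fibers.}
On a high enough model, $\W$ extends to a subbundle $\widetilde\W$ of the pull-back of $T_{\P^N\times B}$, and its projection to $\pi^*T_B$ has image $\pi^*T_B(-D)$ for an effective divisor $D$. Let $D_K$ be the generic fiber of $D$. The forms $P_l$ extend $f$ to a neighborhood of $X$ in $\P^N_K$. Over the generic point of $B$, the differential of this extension gives a morphism $\widetilde\W\to f^*\widetilde\W$ compatible with the projections to $T_B$. Hence $f^*D_K\leq D_K$.

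Let $s>0$. For large $n$ the divisor $d^nL-sD_K$ is big, and therefore so is $(f^n)^*(L-sD_K)$. Thus $L-sD_K$ is big for every $s$, which forces $D_K=0$. Enlarge $\Delta$ so that $D$ lies over its support and so that, over the complement $\Lambda\subset B$, the map $f$ is a morphism on the closure of $X$ in $\P^N\times\Lambda$.

Let $\omega$ be the Fubini--Study form, $\omega_n=d^{-n}(f^n)^*\omega$, and $\omega_B$ a K\"ahler form of mass one on $B$. Let $\rho=-\log\|1_\Delta\|$ for a metric on $\O(\Delta)$ with curvature $(\deg\Delta)\omega_B$. After adding a constant to $\rho$, we have $\rho\geq0$, and the archimedean version of \eqref{local} gives, over $\Lambda$ and for $n\geq j$,
$$\omega_n=\omega_j+dd^c\psi_{j,n},\qquad|\psi_{j,n}|\leq d^{-j}\rho,\qquad dd^c\rho=(\deg\Delta)\,\omega_B.$$
Over $\Lambda$, the form $\omega^r\wedge\omega_B$ is a positive volume form on the fibers of $\widetilde\W$. Hence $\omega^{r+1}\leq C_R\,\omega^r\wedge\omega_B$ on $\widetilde\W$ over the compact set $\{\rho\leq R\}$. Pulling back by $f^n$, we get
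\begin{equation}\label{transverse}
\omega_n^{r+1}\leq C_R\,d^{-n}\,\omega_n^r\wedge\omega_B\quad\text{on $\W$, over }\{\rho\leq R\}.
\end{equation}

\smallskip
{\em Step 2: integration by parts.}
Suppose that $G\cdot\bL^k>0$. Choose a rational $c>0$ with $(G-2c\Pi)\cdot\bL^k>0$, and write $G-2c\Pi=A-A'$ with $A,A'$ nef. By \eqref{zero},
$$(A+m\bL)^{k+1}-(k+1)(A+m\bL)^k\cdot A'=(k+1)m^k(A-A')\cdot\bL^k+O(m^{k-1}).$$
Fix $m$ making this positive. Then fix $j$ so large that it remains positive with $L_j$ in place of $\bL$, and that $\epsilon:=md^{-j}$ satisfies $2\epsilon\deg\Delta\leq c$. We may assume that $L_j$ lives on $\X$. By Siu's inequality (Theorem 2.2.15 of \cite{La}), some multiple $a(G+mL_j-2c\Pi)$ has a non-zero section $\sigma$.

Choose a local generator of $G$, and still write $\eta$ for its image in $\Omega^q_\X$. Then $\sigma$ becomes a local section of $a(mL_j-2c\Pi)$, a bundle which we equip with a metric of curvature $a(m\omega_j-2c\,\omega_B)$. Set
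$$u=\tfrac1a\log\|\sigma\|,\qquad u_n=u-m\psi_{j,n}-2\epsilon\rho.$$
The forms $\Xi=e^{2u}i^{q^2}\eta\wedge\bar\eta$ and $\Xi_n=e^{2u_n}i^{q^2}\eta\wedge\bar\eta$ do not depend on the generator. Moreover,
$$e^{-6\epsilon\rho}\,\Xi\leq\Xi_n\leq e^{-2\epsilon\rho}\,\Xi,\qquad dd^cu_n\geq c\,\omega_B-m\omega_n.$$
Work on a smooth model on which $\omega_n$ is smooth. The last inequality holds over $\Lambda$, and it extends across the remaining fibers because $u_n$ is locally bounded above. For a smooth function $w$ we have
$$i\partial\bar\partial\big(e^{w}i^{q^2}\eta\wedge\bar\eta\big)=e^{w}\big(i\partial\bar\partial w\wedge i^{q^2}\eta\wedge\bar\eta+i^{(q+1)^2}\theta\wedge\bar\theta\big),\qquad\theta=\partial\eta+\partial w\wedge\eta.$$
Regularizing $u_n$ locally, we obtain $dd^c\Xi_n\geq2(c\,\omega_B-m\omega_n)\wedge\Xi_n$ as currents. Pair this with the closed positive form $\omega_n^r$. Stokes' formula gives
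\begin{equation}\label{stokes}
c\int\Xi_n\wedge\omega_n^r\wedge\omega_B\leq m\int\Xi_n\wedge\omega_n^{r+1}.
\end{equation}

The form $\Xi$ is bounded by the $q$-th power of a K\"ahler form in an ample class on $\X$. So the integrals of $\Xi\wedge\omega_n^{r+1}$ and $\Xi\wedge\omega_n^r\wedge\omega_B$ are bounded by intersection numbers, which are bounded independently of $n$. The product of $\Xi$ with a form of complementary degree depends only on the restriction of that form to $\W$. Using \eqref{transverse} over $\{\rho\leq R\}$, we see that the right side of \eqref{stokes} is at most $C(C_Rd^{-n}+e^{-2\epsilon R})$, with $C$ independent of $n$ and $R$. Hence both sides tend to zero.

\smallskip
{\em Step 3: conclusion.}
Over $\Lambda$, the local potentials of $\omega_n$ converge locally uniformly to those of a current $T$. Near each point of a dense Zariski open set $U$, the section $\sigma$ does not vanish, and there are coordinates $(t,w,z)\in\C\times\C^q\times\C^r$ in which $t$ comes from $B$ and $\eta$ is a unit times $dw_1\wedge\dots\wedge dw_q$. There, $\Xi\wedge\omega_B$ is a positive multiple of the volume form in $(t,w)$. If $r=0$, this already contradicts Step 2.

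If $r\geq1$, let $\phi$ be a local potential of $T$. By Step 2 and the continuity of the Monge--Amp\`ere operator \cite{BT}, we have $(dd^c_z\phi)^r=0$ for almost every $(t,w)$, hence for every $(t,w)$. So $\phi(t,w,\cdot)$ is a maximal plurisubharmonic function for each $(t,w)$. Comparing slice by slice, $\phi(t,\cdot,\cdot)$ is maximal too. Thus $(T|_{\X_t})^k$ vanishes on $U\cap\X_t$. But for general $t$ this measure has mass $L^k>0$, and it does not charge proper analytic subsets. This is a contradiction.
\end{proof}

\section{Preliminaries on ultraproducts}\label{ultra}
Fix a non-principal ultrafilter on the positive integers. Limits in $n$, the symbols $O$ and $o$ applied to sequences, and the words ``almost all $n$'' refer to it. Let $K_n=\C(B_n)$ be function fields of curves of genus $g_n$. Let $\bC\subset\bK\subset\bA$ be the ultraproducts of $\C\subset K_n\subset\overline{K_n}$. These fields have the cardinality of $\C$, so every algebraically closed field between $\C$ and $\bA$ is isomorphic to $\C$.

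A variety $X$ over $\bK$ or $\bA$ specializes to varieties $X_n$ for almost all $n$, and the same holds for points, maps and line bundles. By spreading out, their geometric properties, Hilbert polynomials and spaces of sections specialize as well.

For a sequence $\lambda=(\lambda_n)$ of positive numbers, set
$$\bA_\lambda=\{a\in\bA\ |\ h(a_n)=O(\lambda_n)\},\qquad\bA^0_\lambda=\{a\in\bA\ |\ h(a_n)=o(\lambda_n)\}.$$
Both are algebraically closed fields containing $\bC$. Put $\bK_\lambda=\bK\cap\bA_\lambda$.

In the rest of this section we assume $g_n+1=o(\lambda_n)$ and write $F=\bK_\lambda$. Choose non-constant $t_n\in K_n$ with $h(t_n)\leq g_n+1$, and let $t=(t_n)\in F$.

\subsection*{A uniform version of Siu's inequality}
Let $Y$ be a geometrically integral projective variety of dimension $e\geq1$ over $F$. A rational map $\phi:Y\dashrightarrow\P^l$ over $F$ gives a sequence $H$ of nef divisors $H_n=\phi_n^*\O(1)$ on models of the $Y_n$. We call a non-negative rational combination of such sequences a {\em free divisor}. Define, and extend by linearity,
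$$h_H(y)=\lim\frac{h(\phi_n(y_n))}{\lambda_n},\qquad\langle H^{(0)}\cdots H^{(e)}\rangle=\lim\frac{H^{(0)}_n\cdots H^{(e)}_n}{\lambda_n},$$
where $y\in Y(F)$ is in the domain of $\phi$. The second limit is finite, since the numerator is bounded by the height of a Chow form defined over $F$. A constant map given by suitable powers of the $t_n$ defines a free divisor $A_0$ with $h_{A_0}=1$.

\begin{lem}\label{siu}
Let $H,A$ be free divisors on $Y$ with $\langle H^{e+1}\rangle>(e+1)\langle H^eA\rangle$. Then $h_H(y)\geq h_A(y)$ for all $y\in Y(F)$ outside a proper closed subset.
\end{lem}

\begin{proof}
Replace $Y$ by the closure of the graph of all the maps involved. Let $\Y_n$ be the closure of $Y_n$ in the corresponding product of projective spaces over $B_n$. Add the same small free divisor to $H$ and $A$, and rescale. We may then assume that both come from Segre--Veronese embeddings of this product.

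Let $D_n\subset\Y_n$ be a general hyperplane section for $A$ with constant coefficients. It avoids the associated points of the finitely many non-integral fibers. It contains no integral fiber, as containing a given one is a condition of codimension at least two. So $D_n$ is flat over $B_n$.

There is $m_0$, depending only on the Hilbert polynomial of $Y$, such that for $m\geq m_0$ the higher direct images of $mH_n$ vanish and $\pi_*(mH_n)$ is a quotient of a trivial bundle. Its degree is the height of the $m$-th Hilbert point of $Y_n$, which is $O(\lambda_n)$. Its $h^1$ is at most $g_n$ times its rank, which is $o(\lambda_n)$. Therefore
$$\lim\lambda_n^{-1}h^0(\Y_n,mH_n)=\lim\lambda_n^{-1}\chi(\Y_n,mH_n)$$
is finite for all $m\geq m_0$. Being a limit of polynomials in $m$ of degree at most $e+1$, it equals $\langle H^{e+1}\rangle m^{e+1}/(e+1)!+O(m^e)$. In the same way,
$$\lim\lambda_n^{-1}h^0(D_n,mH_n)=\langle H^eA\rangle m^e/e!+O(m^{e-1}).$$
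Restricting $m$ times to $D_n$ gives
$$h^0(\Y_n,mH_n-mA_n)\geq h^0(\Y_n,mH_n)-m\,h^0(D_n,mH_n).$$
For one large $m$, this is positive for almost all $n$. The resulting sections $\sigma_n$ define a non-zero section $\sigma$ on $Y_\bK$. If $\sigma(y)\neq0$, then $H_n-A_n$ has non-negative degree on the curve $y_n$ for almost all $n$.
\end{proof}

\subsection*{Parameter spaces and bundles}
Let $(X,f,L)$ be an embedded polarized endomorphism over $F$, and let $E=F(X)$. We have $\deg\Delta_n=O(\lambda_n)$. So by \eqref{error}, in the numbers $\langle\cdots\rangle$ the limit $L_j\to\bL$ commutes with the limit in $n$.

A {\em parameter space} is a smooth complex projective variety $Z$ with an inclusion $\C(Z)\subset E$ over $\C$. Any two are dominated by a third. Specialization gives morphisms $\iota_n:\X_n\to Z$ from smooth models of the $X_n$. For a divisor $D$ on $Z$, set
$$\deg D=\lim\lambda_n^{-1}\ \iota_n^*D\cdot\bL^k.$$
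This does not change when $Z$ is replaced by a dominating space. A given divisor does not contain $\iota_n(\X_n)$ for almost all $n$, so $\deg$ is non-negative on effective divisors. It is therefore given by a movable curve class on $Z$.

By a {\em bundle} we mean a finite-dimensional $E$-vector space together with an extension to a vector bundle on some parameter space, up to pull-back. A subspace becomes a subbundle on a suitable $Z$, by resolving a map to a Grassmannian bundle. So subspaces and quotients of bundles are bundles, and degrees are additive.

A linear map is {\em regular} if it extends to a morphism on some $Z$. Equivalently, it preserves integrality at every real valuation of $E$ trivial on $\C$. A regular bijection does not decrease the degree. We call a bundle {\em semipositive} if all its quotients have non-negative degree. This property passes to extensions and to targets of regular surjections.

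\begin{lem}\label{tensor}
Let $V$ be a bundle.
\begin{enumerate}
\item If $V$ is semipositive, so is $V\otimes V$.
\item Otherwise, $V$ has a quotient $Q\neq0$ such that every line in $Q^{\otimes m}$ has negative degree, for every $m\geq1$.
\end{enumerate}
\end{lem}

\begin{proof}
We use Theorem 4.2 of \cite{GKP}: with respect to a movable class on $Z$, the maximal slope $\mu_{\max}$ of subsheaves is additive under tensor products. By duality, so is $\mu_{\min}$. Note that on any $Z$, the degree of a subsheaf is at most the degree of the subspace it spans.

In case (1), it follows that $\mu_{\min}(V)\geq0$ on every $Z$ carrying $V$. Apply the theorem on a space where a given quotient of $V\otimes V$ is a quotient bundle.

In case (2), let $Q$ be a quotient of negative degree and of minimal rank. Every non-zero subspace of $Q$ has degree at most $\deg Q$, so $\mu_{\max}(Q)<0$ on every $Z$ carrying $Q$. Apply the theorem on a space where the given line is a subbundle.
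\end{proof}

Finally, we need a form of the absolute Siegel lemma.

\begin{lem}\label{siegel}
Let $\E$ be a nef vector bundle on a smooth projective curve and $p$ a point of the curve. The pull-back of $\E(p)$ to some finite cover is generically generated by global sections.
\end{lem}

\begin{proof}
Let $\zeta=\O(1)$ on the bundle of lines in $\E(p)$. Since $\E$ is nef, $\mathrm{Sym}^{2a}(\E^\vee)(-ap)$ has no sections for $a\geq1$. So $\zeta+\frac12\Pi$ is not big. As $\zeta$ is relatively ample, it is not pseudoeffective. By \cite{BDPP}, there is a covering family of curves on which $\zeta$ has negative degree. These curves dominate the base, and on each of them $\E(p)$ has a line subbundle of positive degree. Such a line bundle acquires a section on a cyclic cover. Take finitely many of these lines spanning the generic fiber, and a common cover.
\end{proof}

\section{Descent to a field of small height}
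We keep the notation of Section \ref{ultra}. The following proposition is the core of the article.

\begin{prop}\label{core}
Assume $g_n+1=o(\lambda_n)$, and let $(X,f,L)$ be an embedded polarized endomorphism over $F=\bK_\lambda$. If
$$\Sigma=\{x\in X(F)\ |\ \hh_{f_n}(x_n)=o(\lambda_n)\}$$
is Zariski dense, then $(X,f,L)_\bA$ is defined over $\bA^0_\lambda$.
\end{prop}

\begin{proof}
The derivation $\partial=(d/dt_n)$ of $\bK$ preserves $F$, because $h(da/dt_n)\leq2h(a)+4g_n$ for $a\in K_n$. Set
$$\T=\{\theta\in\Der_\C E\ |\ \theta|_F=\theta(t)\,\partial\},\qquad\V=\Der_FE\subset\T.$$
The space $\T$ has dimension $k+1$ over $E$ and is closed under brackets. It specializes to $\Der_\C K_n(X_n)$. Call a parameter space $Z$ {\em large} if $\C(Z)$ generates $E$ over $F$ and $t$ is a morphism $Z\to\P^1$. In that case $\T$ is a subspace of $T_Z\otimes E$. For a subspace $\W\subset\T$, we write $\W_Z$ for the induced bundle. It depends on $Z$.

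A point $x\in X(F)$ has a velocity $\dot x$, namely the derivation $\phi\mapsto\partial(\phi(x))$. For a form $\alpha=\sum a_i\,db_i\in\T^\vee$, the value $\alpha(\dot x)=\sum a_i(x)\,\partial(b_i(x))$ is defined for $x$ outside a proper closed subset. Let $\NN^0$ be the space of forms $\alpha$ such that $\alpha(\dot x)=0$ for all $x\in\Sigma$ outside a proper closed subset. Let $\W^0\subset\T$ be its annihilator. Since $\Sigma$ is dense, $dt\notin\NN^0$. Since $f(\Sigma)\subset\Sigma$, the chain rule gives $f^*\NN^0\subset\NN^0$.

\medskip
{\em Step 1: $\W^0_Z$ is semipositive for every large $Z$.}
Otherwise, let $Q$ be a quotient as in Lemma \ref{tensor}(2). On some $Z'$ dominating $Z$, both $\W^0_Z$ and $Q$ are vector bundles, and $Q$ is a subbundle of $A^{\oplus(l+1)}$ for a very ample $A$.

By the definition of $\NN^0$, for a dense set of $x\in\Sigma$ the velocity $\dot x$ lies in $\W^0$ and has non-zero image in $Q$. This image defines a point $p(x)\in\P^l(F)$. Let $c_n=\iota_n\circ x_n:B_n\to Z'$. The differential of the induced map $B_n\to Z$ gives a non-zero morphism
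$$T_{B_n}\to c_n^*\W^0_Z\to c_n^*Q\subset(c_n^*A)^{\oplus(l+1)}.$$
Hence $h(p(x)_n)\leq\deg c_n^*A+2g_n-2$.

Let $Y\subset X\times\P^l$ be a component of the Zariski closure of the points $y=(x,p(x))$ which dominates $X$. It is geometrically integral, since its rational points are dense. Let $H$ be the free divisor coming from $\P^l$. By the above and by \eqref{tate}, a dense set of $y\in Y(F)$ satisfies
\begin{equation}\label{taut}
h_H(y)\leq h_A(y),\qquad h_{L_j}(y)\leq Cd^{-j}\quad\text{for all }j,
\end{equation}
where $C=\lim\lambda_n^{-1}\deg\Delta_n$.

The generic fiber of $Y\to X$ is a subvariety of the space of lines in $Q$. Let $s$ be its dimension and $\delta$ its degree. Its Chow form spans a line in $Q^{\otimes\delta(s+1)}$. Restricting to complete intersection curves in $\X_n$ and using the formula for the height of a Chow form, we find that this line has degree
$$\delta(s+1)\deg A-\langle H^{s+1}\bL^k\rangle=(s+1)\langle H^sA\bL^k\rangle-\langle H^{s+1}\bL^k\rangle.$$
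By the choice of $Q$, this number is negative. Call it $-\beta$, and put $e=k+s=\dim Y$. Using $\bL^{k+1}=0$ and the fact that $A$ and $\bL$ come from $X$, we get
$$\langle(H+m\bL)^{e+1}\rangle-(e+1)\langle(H+m\bL)^eA\rangle=\binom{e+1}{k}\beta\,m^k+O(m^{k-1}).$$
Fix $m$ making this positive. It stays positive when $A$ is replaced by $A+\epsilon A_0$ for a small fixed rational $\epsilon>0$, and $\bL$ by $L_j$ for any large $j$. By Lemma \ref{siu} and \eqref{taut}, we get $\epsilon\leq mCd^{-j}$ for all large $j$. This is absurd.

\medskip
{\em Step 2: closing under brackets.}
Let $\W\subset\T$ be such that $\W_Z$ is semipositive for every large $Z$. We claim that $\W'=\W+[\W,\W]$ has the same property. Given $Z$, choose $Z'$ dominating it on which $\W$ is a subbundle of the pull-back of $T_Z$. The annihilator of this subbundle is locally generated by forms $\alpha=\sum a_i\,dz_i$, with $a_i$ and $z_i$ regular on $Z'$. For $\theta,\theta'\in\W$,
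$$\alpha([\theta,\theta'])=\sum_i\big(\theta'(a_i)\theta(z_i)-\theta(a_i)\theta'(z_i)\big).$$
So the bracket defines a regular surjection $\W_{Z'}\otimes\W_{Z'}\to\W'_Z/\W_Z$. The claim follows from Lemma \ref{tensor}(1).

If $\NN$ is the annihilator of $\W$, that of $\W'$ is $\{\alpha\in\NN\ |\ d\alpha\in\NN\wedge\T^\vee\}$. It is stable under $f^*$ if $\NN$ is. Starting from $\W^0$ and iterating, we reach a subspace $\W\not\subset\V$ which is closed under brackets and semipositive for every large $Z$, and whose annihilator $\NN$ satisfies $f^*\NN\subset\NN$.

\medskip
{\em Step 3: $\deg\V_Z\geq0$ for every large $Z$.}
Give $\NN\subset\T_Z^\vee$ the induced structure, and let $q$ be its rank. The differential of $\iota_n$ is a morphism $T_{\X_n}\to\iota_n^*\T_Z$, which is generically an isomorphism. If $q\geq1$, its dual gives a non-zero morphism $\iota_n^*\det\NN\to\Omega^q_{\X_n}$. Proposition \ref{conormal} applies to it for almost all $n$. So $\deg\NN\leq0$ in all cases, and
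$$\deg\T_Z=\deg\W_Z-\deg\NN\geq0.$$
Moreover, $dt$ is a regular bijection from $\T_Z/\V_Z$ to $t^*T_{\P^1}$. The latter has degree zero, because $h(t_n)=o(\lambda_n)$. Hence $\deg\V_Z\geq0$.

\medskip
{\em Step 4: the relative log canonical class has non-positive degree.}
Fix $j\geq0$. Choose a finitely generated subfield $\C(S)\subset F$ containing $t$, over which $X$ and $f$ are defined. Spread $X$ out birationally to a morphism $\pi:Z\to S$, such that $L_0$ and $L_j$ live on $Z$. By weak toroidalization (Theorem 2.1 of \cite{AK}), after modifying $Z$ and $S$ we may assume that they are smooth and that $\pi$ is log smooth for simple normal crossing divisors $D_Z$ and $D_S$. Discarding the horizontal components of $D_Z$ preserves log smoothness, so we take $D_Z=\pi^{-1}(D_S)_{\rm red}$. Put
$$G=K_Z+D_Z-\pi^*(K_S+D_S)=\det\Omega_{Z/S}(\log).$$
We claim that $\deg G\leq0$.

Cover $Z$ by finitely many affine open sets $U$ with two properties. First, $\pi^*D_S$ has an equation $w\in\C(S)$ on $U$. Second, $\Omega_Z(\log D_Z)$ is generated on $U$ by finitely many forms $dz/z$, with $z$ dividing $w$ in $\O(U)$. Fix an integer $R\geq1$. Choose a large $Z'$ dominating $Z$ on which all the functions
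$$\psi=z^aw^{-b},\qquad1\leq a\leq R,\quad0\leq b\leq R,$$
are morphisms to $\P^1$.

Let $v$ be a real valuation of $E$, trivial on $\C$ and centered in $U$. Since $0\leq v(z)\leq v(w)$, Dirichlet's approximation theorem gives one such $\psi$ with $|v(\psi)|\leq v(w)/R$. One of $\psi^{\pm1}$ is regular at the center of $v$ on $Z'$. Let $\theta\in\V_{Z'}$ be integral at $v$. As $\theta(w)=0$, we get
$$v(\theta(z)/z)=v(\theta(\psi)/\psi)\geq-v(w)/R.$$
Thus the natural map from $\det\V_{Z'}$ to $-G$ has poles bounded by $\frac kR\pi^*D_S$. By Step 3,
$$0\leq\deg\V_{Z'}\leq-\deg G+\tfrac kR\deg\pi^*D_S.$$
Letting $R\to\infty$ proves the claim.

\medskip
{\em Step 5: an adjoint map of small degree.}
Fix $m$ such that $|K_{\widetilde X}+mL|$ defines a birational map on a resolution $\widetilde X$ of $X$. The space $V=H^0(\widetilde X,K_{\widetilde X}+mL)$ does not depend on the resolution. Each basis of $V_n\otimes\overline{K_n}$ defines a map $\Phi$ to projective space, and a nef divisor $H=\Phi^*\O(1)$ on a model. Let $\nu_n\geq0$ be the infimum of $H\cdot\bL^k$ over all bases. We claim that $\nu_n=o(\lambda_n)$.

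Take $j$ and $Z\to S$ as in Step 4. For almost all $n$ we have a morphism $B_n\to S$, with image not contained in $D_S$, and the generic fiber of $Z\times_SB_n$ is a resolution of $X_n$. Fix such an $n$. Choose a finite subset of $B_n$ containing the preimage of $D_S$ and the support of $\Delta_n$. Let $B'\to B_n$ be a cover which is totally ramified over this set, and whose degree $\ell$ is at least its cardinality. The reduced preimage $D'\subset B'$ of the set then has at most $\ell$ points.

Let $\pi:\ZZ\to B'$ be the normalization of the main component of $Z\times_SB'$, and let $D_\ZZ=\pi^{-1}(D')_{\rm red}$. This is the saturated logarithmic base change of $Z\to S$ to $(B',D')$. Log smoothness and relative log differentials are preserved by such base change \cite{Ka}. Hence
$$K_{\ZZ/B'}+D_\ZZ-\pi^*D'\sim G.$$
Write $mL_j\sim_\Q mL_0+M$, where $M$ is a $\Q$-Cartier divisor supported over $D'$. On a log resolution $\Y\to\ZZ$, the divisor $mL_0+\lceil M\rceil$ is $\Q$-linearly equivalent to a klt boundary, because $L_j$ is semiample. The direct image of a Cartier divisor $\Q$-linearly equivalent to the relative log canonical divisor of such a pair is weakly positive (Theorem D of \cite{DM}), and over a curve this means nef. So
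$$\E=\pi_*\O_\Y\big(K_{\Y/B'}+mL_0+\lceil M\rceil\big)$$
is nef. Its generic fiber is $V_n\otimes\C(B')$.

On $\ZZ$ we have $\lceil M\rceil\leq M+D_\ZZ$. Therefore every local section of $\E$, seen as a rational section of $G+mL_0$ on $\ZZ$, has divisor at least $-M-\pi^*D'$. This inequality between $\Q$-Cartier divisors survives pull-back and linear combinations with regular coefficients. By Lemma \ref{siegel}, for $p\in B'$ there is a basis of $V_n\otimes\overline{K_n}$ for which
$$G+mL_j+\pi^*(D'+p)-H$$
is $\Q$-effective. Intersect with $\bL^k$, and use \eqref{error} and \eqref{zero}:
$$\nu_n\leq\iota_n^*G\cdot\bL^k+(md^{-j}\deg\Delta_n+2)\deg X.$$
By Step 4, $\lim\nu_n/\lambda_n\leq mCd^{-j}\deg X$. Since $j$ is arbitrary, the claim follows.

\medskip
{\em Step 6: conclusion.}
For each $n$ choose a basis with $H\cdot\bL^k\leq\nu_n+1$. These bases define a map $\Phi$ on $X_\bA$ which is birational onto its image. Put $A=H+f_n^*H$ and $a=2\nu_n+2$, so that $A\cdot\bL^k\leq a$ by \eqref{zero}. The Khovanskii--Teissier inequality (Theorem 1.6.1 of \cite{La}) gives
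$$A^{k+1}\cdot\big((\bL+a\Pi)^{k+1}\big)^k\leq\big(A\cdot(\bL+a\Pi)^k\big)^{k+1}.$$
Here $(\bL+a\Pi)^{k+1}=(k+1)a\deg X$, while $A\cdot(\bL+a\Pi)^k\leq C'a$ with $C'$ independent of $n$. Hence $A^{k+1}=O(a)=o(\lambda_n)$.

Now $A^{k+1}$ is the height of the Chow form of the graph of $\Phi_n\circ f_n\circ\Phi_n^{-1}$, in the Segre embedding. So $\Phi(X)$ and $\Phi\circ f\circ\Phi^{-1}$ are defined over $\bA^0_\lambda$. Lemma \ref{quotient} finishes the proof.
\end{proof}

We now remove the assumption on the height of the equations.

\begin{thm}\label{descent}
Let $\mu_n\geq g_n+1$, and let $(X,f,L)$ be an embedded polarized endomorphism over $\bK$. If the points $x\in X(\bK)$ with $\hh_{f_n}(x_n)=O(\mu_n)$ are Zariski dense, then $(X,f,L)$ is defined over $\bK_\mu$.
\end{thm}

\begin{proof}
Choose $N+2$ of these points in general position, and coordinates on $\P^N$ in which they form the standard frame. Let $\lambda_n$ be the height of the Chow form of the graph of $f_n$ in these coordinates. It suffices to show that $\lambda_n=O(\mu_n)$.

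Suppose not, so that $\mu_n=o(\lambda_n)$. The embedded triple is defined over $\bK_\lambda$. By \eqref{tate}, so are the given points. By Proposition \ref{core}, there is $\tau\in\mathrm{PGL}_{N+1}(\bA)$ such that $\tau(X)$ and $\tau f\tau^{-1}$ have equations over $\bA^0_\lambda$. Applying \eqref{tate} to these equations, we see that $\tau$ sends the standard frame to points of $\P^N(\bA^0_\lambda)$. So $\tau$ itself is defined over $\bA^0_\lambda$, and so is the graph of $f$. This says that $\lambda_n=o(\lambda_n)$, which is absurd.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{genus} and Corollary \ref{lang}}

\begin{proof}[Proof of Theorem \ref{main}]
Both points are proved by contradiction, starting from a sequence of endomorphisms $f_n$ over fields $K_n$. We may assume that all the $K_n$ have the same degree $\gamma'\leq\gamma$ over $\C(t)$. We apply the previous sections to the constant sequence $\C(t)$. Thus $\bK$ is now the ultrapower of $\C(t)$, and the ultraproduct $\bK'\subset\bA$ of the $K_n$ has degree $\gamma'$ over $\bK$.

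The $f_n$ define an endomorphism $f$ of $\P^k_{\bK'}$. Let $(X',f',L')$ be its Weil restriction to $\bK$, polarized by the norm of $\O(1)$. Over $\bA$ it is the product of the conjugates of $f$, and there is a projection $p:X'_\bA\to\P^k_\bA$ with $p\circ f'=f\circ p$. The identification $X'(\bK)=\P^k(\bK')$ preserves the canonical heights of the specializations, computed relative to $\C(t)$ on the left and to $K_n$ on the right.

The elements of $\bK$ of bounded height form the field $\bC(t)$. Suppose that $(Y,\varphi)$ is an embedded polarized endomorphism over $\bC(t)$ and that $y\in Y(\bK)$ satisfies $\hh_{\varphi_n}(y_n)=O(1)$. Then $y\in Y(\bC(t))$ by \eqref{tate}. For each fixed $j$ we have $h(\varphi^j(y))=h(\varphi_n^j(y_n))$ for almost all $n$. So \eqref{tate} also gives
\begin{equation}\label{limit}
\hh_\varphi(y)=\lim\hh_{\varphi_n}(y_n),
\end{equation}
where the left side is computed over the function field $\bC(t)$.

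\medskip
We first prove (1). Suppose that $x_n\in\P^k(K_n)$ and that $\hh_{f_n}(x_n)$ is strictly decreasing. Let $x\in X'(\bK)$ be the corresponding point. Its orbit is infinite, since the heights are positive. Choose $a\geq0$ and $b\geq1$ such that the closure of the $f'^b$-orbit of $f'^a(x)$ is irreducible, and smooth at $f'^a(x)$. Let $Y$ be its normalization, $\varphi$ the lift of $f'^b$, and $y$ the lift of $f'^a(x)$. Polarize $Y$ by a multiple of $L'$ which makes it embedded. Then $\hh_{\varphi_n}(y_n)$ is a fixed positive multiple of $\hh_{f_n}(x_n)$ for almost all $n$.

The orbit of $y$ is dense, and each of its points has bounded canonical heights. By Theorem \ref{descent} with $\mu_n=1$, we may assume that $(Y,\varphi)$ is embedded over $\bC(t)$. Then $y\in Y(\bC(t))$.

Choose a finitely generated $\C$-algebra $R\subset\bC$ such that $R[t]$ contains coordinates of $y$ and the coefficients of forms defining $\varphi$. For almost all $n$, a homomorphism $R\to\C$ takes these data to $y_n$ and $\varphi_n$. The degree of a map $\P^1\to\P^N$ can only drop under specialization. So for these $n$ we have $h(\varphi_n^j(y_n))\leq h(\varphi^j(y))$ for all $j$ at once. By \eqref{limit},
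$$\hh_{\varphi_n}(y_n)\leq\hh_\varphi(y)=\lim_i\hh_{\varphi_i}(y_i).$$
This is impossible for a strictly decreasing sequence.

\medskip
We now prove (2). Suppose that, for each $n$, the points of $\P^k(K_n)$ of canonical height less than $\mu_n:=h(f_n)/n$ lie on no hypersurface of degree at most $n$. In particular $\mu_n>0$. The set
$$\Sigma=\{x\in X'(\bK)\ |\ \hh_{f'_n}(x_n)=O(\mu_n)\}$$
is stable under $f'$, and $p(\Sigma)$ is Zariski dense. Among the components of the closure of $\Sigma$ which dominate $\P^k$, consider those of maximal dimension. The finite map $f'$ sends each of them onto one of them, so one is periodic. Let $(Y,\varphi)$ be its normalization with the return map, embedded by a multiple of $L'$. The points of $Y(\bK)$ of canonical height $O(\mu_n)$ are dense.

We claim that $(Y,\varphi)_\bA$ is defined over $\bA_\mu$. If $\lim\mu_n>0$, this follows from Theorem \ref{descent} applied to $\max(1,\mu_n)$. If $\lim\mu_n=0$, the same theorem shows that $(Y,\varphi)$ is defined over $\bC(t)$. By \eqref{limit}, its $\bC(t)$-points of height zero are dense. By Theorem \ref{GVthm}, $(Y,\varphi)_\bA$ is then defined over $\bC\subset\bA_\mu$.

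By Lemma \ref{quotient}, $f$ is conjugate to an endomorphism over $\bA_\mu$. Hence $h(f_n)=O(\mu_n)$, which contradicts the definition of $\mu_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}]
If the statement fails, there are $K_n$ and $f_n$ such that the points $x\in\P^k(K_n)$ with
$$\hh_{f_n}(x)+g_n+1<\mu_n:=h(f_n)/n$$
lie on no hypersurface of degree at most $n$. Then $\mu_n\geq g_n+1$, and Theorem \ref{descent} applies to $f=(f_n)$ over the ultraproduct of the $K_n$. It gives $h(f_n)=O(\mu_n)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lang}]
Let $c$ and $\delta$ be given by Theorem \ref{main}(2). Consider the variety over $\Q$ parametrizing triples $(f,x,W)$, where $W$ is a hypersurface of degree $\delta$. The conditions ``$f^i(x)\in W$ for $0\leq i\leq m$'' define a decreasing sequence of closed subsets. It stabilizes at some $m=m(k,d,\delta)$.

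If $\hh_f(x)<cd^{-m}h(f)$, then $x,f(x),\dots,f^m(x)$ all have height less than $c\,h(f)$. So they lie on a hypersurface of degree $\delta$, which then contains the whole orbit of $x$.
\end{proof}

\section{Two examples}\label{examples}

\begin{prop}
Let $f(z)=z+1+t/z$ over $\C(t)$. For every integer $m\geq2$, we have $\hh_f(-m)=\frac12-2^{-m-1}$. In particular, the set in Theorem \ref{main}(1) need not be discrete.
\end{prop}

\begin{proof}
Let $z_j=f^j(-m)$. For $j\geq1$, the function $z_j$ has a simple pole at infinity. Counting poles gives $h(z_{j+1})=2h(z_j)$ if $z_j(0)\neq0$, and $h(z_{j+1})=2h(z_j)-1$ if $z_j(0)=0$.

For $j\leq m$ we have $z_j(0)=j-m$. Moreover $z_m'(0)=-s$, where $s=1+\frac12+\dots+\frac1m>1$. Thus $z_{m+1}(0)=1-1/s>0$, and $z_j(0)>0$ for all $j>m$. Since $h(z_1)=1$, we get $h(z_j)=2^{j-m-1}(2^m-1)$ for $j>m$. The same count gives $\hh_f(1)=\frac12$, so the limit $\frac12$ is itself a height.
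\end{proof}

\begin{prop}
For every prime $p$ and every $N\geq1$, there are an endomorphism $f$ of $\P^2$ of degree $p$ over $\overline{\mathbb F}_p(t)$ and a rational point $x$ with $\hh_f(x)=p^{-N-1}$.
\end{prop}

\begin{proof}
Let $\tau$ be the Frobenius of $\overline{\mathbb F}_p$. Choose $y_0\in\overline{\mathbb F}_p$ such that $y_0,\tau y_0,\dots,\tau^Ny_0$ are linearly independent over $\mathbb F_p$, and put $y_i=(1+\tau)^iy_0$. Then $y_0,\dots,y_N$ are independent as well. Let $W$ be the $\mathbb F_p$-span of $y_0,\dots,y_{N-1}$. The polynomial $\prod_{w\in W}(y-w)$ is additive of degree $p^N$, so there are $e_0,\dots,e_N\in\overline{\mathbb F}_p$ with
$$\Psi(y):=\prod_{w\in W}(y-w)^{1/p^N}=\sum_{m=0}^Ne_m(1+\tau^{-1})^my.$$
Put $y_i=0$ for $i<0$ and $b_l=\sum_me_m\,y_{l+m}^{1/p^m}$. For $l\geq0$ we have $b_l=\Psi(y_l)$. Hence $b_0=\dots=b_{N-1}=0$ and $b_N\neq0$. Set
$$a=\sum_{m=0}^N(e_mt)^{p^m},\qquad z_0=-\sum_{l=-N}^{-1}(b_lt)^{p^{-1-l}},\qquad f(y,z)=(y^p+y,\ z^p+ay).$$
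The map $f$ extends to an endomorphism of $\P^2$, and $f^j(y_0,z_0)=(y_j,z_j)$ with
$$z_j=z_0^{p^j}+\sum_{i=0}^{j-1}\sum_{m=0}^N\big(e_m\,y_i^{1/p^m}\,t\big)^{p^{j-1-(i-m)}}.$$
Group the terms according to $l=i-m$. For $j>2N$, the terms with $l<0$ cancel $z_0^{p^j}$, and those with $0\leq l\leq N$ contribute $(b_lt)^{p^{j-1-l}}$. The remaining terms have smaller degree. So $\deg z_j=p^{j-1-N}$, and $x=(y_0,z_0)$ has the required height.
\end{proof}

\end{document}
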